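# THE GAUSSIAN SCALING LIMIT OF THE EFFECTIVE ACTION OF AN INTERACTING ELECTRON GAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the euclidean effective action of an interacting Fermi gas in a slowly varying electromagnetic potential has a quadratic scaling limit, given by the random phase approximation. For metals with long-range density-density interactions, scaled so as to survive in the limit, this establishes the "quasi-theorem" and the "Assumption P" on which Fröhlich, Götschmann and Marchetti based their bosonization. The potential depends on time, and neither its amplitude nor the rescaled interaction is assumed small. The state is the exact ground state. We treat regular interactions in every dimension and the Coulomb interaction, without cutoff, in two and three dimensions. Convergence holds in the mean over the amplitude and is uniform in the volume, so that it applies to high-density jellium in the thermodynamic limit. We deduce a large deviation principle for the charge density and an orthogonality catastrophe for static sources.

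## 1. Introduction and summary of main results

In [1], Fröhlich, Götschmann and Marchetti describe a Fermi system by a gauge form $b$ whose curvature is dual to the electric current. The action of $b$ is obtained by Fourier transformation from the effective action $S(A)$ of an external potential. Their applications to metals rest on two hypotheses about the rescaled potentials $A^{(\lambda)}=\lambda^{-1}A(\cdot/\lambda)$, as $\lambda\to\infty$.

- The *quasi-theorem*: the leading part $S^\star$ of the effective action is quadratic.
- *Assumption P*: switching on a long-range repulsion $V$ commutes with the scaling limit. The polarization tensor $\Pi^\star$ of the free gas then becomes $((\Pi^\star)^{-1}+V)^{-1}$, as in the random phase approximation (RPA).

Our purpose is to derive both statements from the Schrödinger equation.

**The model.** Fix the dimension $d\ge1$, the number $\nu$ of spin states and a length $\ell>0$. We set the mass and the Fermi momentum equal to one, measure distances and times in units of $\lambda$, and write $h=1/\lambda$, $p=-ih\nabla$. The particles move on the torus $\Lambda=(\mathbf R/L\mathbf Z)^d$, where $L$ is an *arbitrary* integer multiple of $\ell$. Put
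$$
\Lambda^*=\tfrac{2\pi}{L}\mathbf Z^d,\qquad \Gamma=\tfrac{2\pi}{\ell}\mathbf Z^d,\qquad M=\lambda^{d-1}L^d,\qquad N=\lfloor\rho\lambda^dL^d\rfloor ,
$$
where $\rho$ is $\nu(2\pi)^{-d}$ times the volume of the unit ball. The Hamiltonian of $N$ fermions is
$$
H=\sum_j\frac{p_j^2}{2h}+V,\qquad V=\frac1{2M}\sum_{q\in\Lambda^*}\hat w(q)\sum_{i\ne j}e^{iq\cdot(x_i-x_j)} . \tag{1.1}
$$
We take $\hat w(0)=0$ (a neutralizing background) and, for $q\neq0$,
$$
\hat w(q)=\frac{\kappa^2}{|q|^2}+\hat u(q),\qquad 0\le \hat u(q)=\hat u(-q)\le C(1+|q|)^{-d-2}, \tag{1.2}
$$
with $\kappa=0$ unless $d=2$ or $3$. In microscopic units the pair potential has Fourier transform $\hat w(\lambda\,\cdot)$. For $d=3$ and $\hat u=0$, (1.1) is jellium with $r_s\propto\lambda^{-2}$, and $\lambda$ is proportional to the screening length.

We call $A=(A_0,\mathbf A)$ *admissible* if it vanishes for large $|t|$ and is piecewise continuous in $t$, with values in the smooth $\ell$-periodic functions of $x$. Complex values are allowed. Minimal coupling to $A^{(\lambda)}$ gives, at imaginary time $t$,
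$$
H_A(t)=\sum_j\Big[\frac{(p_j-h\mathbf A(t,x_j))^2}{2h}-iA_0(t,x_j)\Big]+V .
$$
Let $\Psi_0$ be any normalized ground state of $H$ with definite total momentum, and let $E$ be its energy. Let $l_A(t)$ be the expectation in $\Psi_0$ of the part of $H_A(t)$ linear in $A$. As in [1], we remove this trivial term and define
$$
e^{-S(A)}=\Xi(A)=\Big\langle\Psi_0,\ {\rm T}\exp\Big(-\int (H_A(t)-E-l_A(t))\,dt\Big)\Psi_0\Big\rangle . \tag{1.3}
$$
The function $\Xi(zA)$ is entire in $z$. We fix the branch of $S(sA)$, $s\geq 0$, by continuation from $S(0)=0$, passing above any real zeros.

**The limiting action.** Let $d\sigma(v)$ be $\nu(2\pi)^{-d}$ times the surface measure on the unit sphere (counting measure if $d=1$). Then $\int v_iv_j\,d\sigma=\rho\,\delta_{ij}$. Write
$$
A(t,x)=\sum_{k\in\Gamma}\hat A(t,k)e^{ik\cdot x},\qquad A^\pm=\int e^{\mp i\omega t}\hat A(t,\pm k)\,dt,\qquad a^\pm(v)=-iA_0^\pm-v\cdot\mathbf A^\pm ,
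$$
and set $\langle f\rangle_{\omega,k}=\int\frac{k\cdot v}{i\omega+k\cdot v}f(v)\,d\sigma$. Omitting the subscripts, we define
$$
S^\star(A)=\frac12\sum_{k\in\Gamma}\int\frac{d\omega}{2\pi}\Big\{\rho\,\mathbf A^+\!\cdot\mathbf A^--\langle a^+a^-\rangle+\frac{\hat w(k)\langle a^+\rangle\langle a^-\rangle}{1+\hat w(k)\langle1\rangle}\Big\}. \tag{1.4}
$$
The first two terms give the free tensor $\Pi^\star$, and the third is its RPA correction. The integrand is gauge invariant at each $(\omega,k)$. Indeed, for $A^+=(i\omega,ik)$ one has $a^+=-i(i\omega+k\cdot v)$, so $\langle a^+\rangle=0$ and the first two terms cancel. The same holds for $A^-$. For $\mathbf A=0$ the integrand is $\Pi A_0^+A_0^-$, where
$$
\Pi(\omega,k)=\frac{\Pi_0}{1+\hat w(k)\Pi_0},\qquad \Pi_0=\langle 1\rangle=\int\frac{(k\cdot v)^2}{\omega^2+(k\cdot v)^2}\,d\sigma . \tag{1.5}
$$

**Theorem.** *Let $A$ be admissible. As $\lambda\to\infty$, uniformly in $L$ and in the choice of $\Psi_0$,*
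$$
M^{-1}\,{\rm Re}\,S(A)\ \ge\ {\rm Re}\,S^\star(A)-o(1), \tag{1.6}
$$
$$
\int_0^1\big|M^{-1}S(sA)-s^2S^\star(A)\big|\,ds\ \longrightarrow\ 0 . \tag{1.7}
$$

The case $L=\ell$ corresponds to the order of limits used in [1], where the cube is enlarged only after $\lambda\to\infty$. Because of the uniformity in $L$, the thermodynamic limit may also be taken first. Then (1.7) determines the action per unit volume.

**Earlier work.** The quadratic form of the limit was derived through expansions in $A$ and $\lambda^{-1}$ in [2]. The underlying cancellation of fermion loops with more than two legs is analyzed, order by order, in [3,4]. Porta, Scola and Singh [5] proved that linear response is asymptotically exact for free and weakly interacting one-dimensional systems. For free fermions at a single time, the corresponding statement is the strong Szegő theorem; see [6].

For interacting systems with $d>1$, rigorous bosonization has concerned the correlation energy and states with far fewer than $M$ collective excitations, mostly on a fixed torus [7,8,9]. In the thermodynamic limit, an upper bound on the correlation energy is proved in [10], and a proof of the Gell-Mann–Brueckner formula is given in [11]. These results do not determine (1.3). The potential $A^{(\lambda)}$ creates of order $M$ particle-hole pairs, and $\Xi(A)$ is exponentially large or small in $M$. An approximation of states in norm, with an error that is a power of $\lambda$, cannot resolve such a quantity.

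We do not approximate the ground state. We conjugate the evolution by a non-unitary deformation of the Fermi sea which removes the source almost completely. This yields an upper bound on $|\Xi(zA)|$ for all complex $z$. The exponent of the bound is harmonic in $z$ and is attained at $z=0$, so the bound must be sharp.

The deformation generalizes the chiral gauge transformation of the Schwinger model. Its unitary version underlies nonlinear bosonization [12]. Combining a one-sided bound with analyticity has a precedent in Johansson's proof of the Szegő theorem [13].

**Remark 1.1.** We do not exclude zeros of $\Xi$, at which $S$ is infinite; this is the reason for the average in (1.7). We obtain no rate of convergence. We make no claim about interactions held fixed on the microscopic scale, current-current interactions, superconductors, or real time.

The paper is organized as follows. Sect. 2 contains estimates relative to the ground state. In Sect. 3 we deform the interaction. In Sect. 4 we remove the source and prove (1.6), and in Sect. 5 we deduce (1.7). Applications are given in Sect. 6.

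## 2. Preliminaries: estimates relative to the ground state

Throughout, $h$ is small. Constants $C$ are independent of $h$, $L$ and $\Psi_0$. The symbol $o(1)$ refers to $h\to0$, uniformly in $L$ and $\Psi_0$. For a vector $k$ we write $\langle k\rangle=(1+|k|^2)^{1/2}$.

Let $P$ project onto $N$ plane waves of lowest kinetic energy, and let $p_F$ be the largest $|p|$ among them. Their Slater determinant is the Fermi sea. Sums over $p\in h\Lambda^*$ include spin. Let $e_q$ be multiplication by $e^{iq\cdot x}$. For a one-particle operator $b$, put
$$
d\Gamma(b)=\sum_jb_j,\qquad {:}b{:}=d\Gamma(b)-{\rm Tr}\,Pb,\qquad \rho_q=d\Gamma(e_q).
$$
We also set $\theta_q=\min(h|q|,1)$.

Attaching a cube of side $2\pi h/L$ to each lattice point and comparing volumes gives
$$
p_F=1+O(h),\qquad hN/M=\rho+O(h),\qquad {\rm rank}\,[P,e_q]\le CM\theta_q/h . \tag{2.1}
$$
In the same way, for smooth $f$, the divergence theorem gives
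$$
\frac hM\,{\rm Tr}\,P\,(k\cdot\nabla f)(p)=\int k\cdot v\,f(v)\,d\sigma+O(h). \tag{2.2}
$$
For $q\ne0$ define
$$
\hat w_1(q)=\frac{\kappa^2}{|q|^2(1+h^2|q|^2)}+\hat u(q).
$$
From (1.2), and by comparing the sum with an integral,
$$
\hat w\,\theta_q\le Ch\,\hat w_1^{1/2},\qquad \hat w_1\theta_q^2\le Ch^2,\qquad \sum_{q\ne0}\hat w_1\theta_q\le ChM . \tag{2.3}
$$

All errors will be measured in the norm
$$
\|X\|_K=\sup_\psi\frac{|\langle\psi,X\psi\rangle|}{\langle\psi,K\psi\rangle},\qquad K=H-E+M\ \ge M ,
$$
where $\psi$ ranges over the form domain $H^1$. A scalar of size $o(M)$ has norm $o(1)$. Below, $\psi$ is normalized and $\langle X\rangle_\psi=\langle\psi,X\psi\rangle$.

Let $c_p^*,c_p$ be the creation and annihilation operators. Put $n_p=c_p^*c_p$ outside the sea and $n_p=c_pc_p^*$ inside it, and set
$$
\mathcal N=\sum_p n_p,\qquad \tau_p=1+|p^2-p_F^2|/2h .
$$
The first lemma is a version of Onsager's argument, used for this kind of problem in [7].

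**Lemma 2.1.**
$$
\sum_p\tau_pn_p+\frac1M\sum_{q\ne0}\hat w_1(q)\rho_q^*\rho_q\le CK .
$$

*Proof.* On the $N$-particle space,
$$
H=E'+T+W+V_2,\qquad T=\sum_p(\tau_p-1)n_p,\qquad W=\frac1{2M}\sum_{q\neq0}\hat w_1\rho_q^*\rho_q .
$$
Here $E'$ is a constant, and $V_2$ is the interaction with coefficients $\hat w-\hat w_1=\kappa^2h^2/(1+h^2q^2)$. With the mode $q=0$ restored, these are the coefficients of a periodized Yukawa potential, which is positive. Hence $V_2\ge-\kappa^2h^2N^2/2M\ge-CM$.

In the Fermi sea $T$ vanishes, and $V_2$ has only a nonpositive exchange energy. The expectation of $W$ there is at most $CM$, by (2.1) and (2.3). Thus $E\le E'+CM$, and $T+W\le H-E+CM$. Finally, at most $CM$ states have $\tau_p\le2$, so $\mathcal N\le T+CM$. ∎

**Lemma 2.2.** *(a) For bounded $b$, $\ \|{:}b{:}\|_K\le Ch^{-1/2}\|b\|$.*

*(b) Let $k\in\Gamma$, and let $f$ be continuous with $\|f\|_*=\sup|f(p)|/\langle p\rangle<\infty$. Denote by $\|f\|_\sigma$ the norm of its restriction in $L^2(d\sigma)$. Then*
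$$
\|{:}e_kf(p){:}\|_K\le C\langle k\rangle^3\|f\|_*,\qquad \|{:}e_kf(p){:}\|_K\le C_0\langle k\rangle^3\|f\|_\sigma+o(1).
$$
*The constants do not depend on $k$ or $f$. For fixed $k$, the $o(1)$ is uniform on $\|\cdot\|_*$-compact sets.*

*Proof.* (a) Let $\gamma$ be the one-particle density matrix of $\psi$. The two diagonal blocks of $\gamma-P$ have a sign, and their trace norms add up to $\langle\mathcal N\rangle_\psi\le 2N$. By the Schwarz inequality, $\|P^\perp\gamma P\|_1\le(N\langle\mathcal N\rangle_\psi)^{1/2}$. Therefore
$$
\|\gamma-P\|_1\le C(N\langle\mathcal N\rangle_\psi)^{1/2}\le Ch^{-1/2}\langle K\rangle_\psi .
$$

(b) Let $F_p=|\langle c^*_{p+hk}c_p\rangle_\psi|$ if $k\neq0$, and $F_p=\langle n_p\rangle_\psi$ if $k=0$. Then $0\le F_p\le1$, and we must bound $\sum|f(p)|F_p$.

If $p$ and $p+hk$ are both inside or both outside the sea, then $F_p\le\frac12\langle n_p+n_{p+hk}\rangle_\psi$. Since $\langle p\rangle^2\le C\tau_p$, we also have $\tau_p\le C\langle k\rangle^2\tau_{p+hk}$. There are at most $CM|k|$ other values of $p$, and for them $\tau_p\le C\langle k\rangle^2$. Lemma 2.1 now gives
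$$
\sum_p\tau_pF_p\le C\langle k\rangle^3\langle K\rangle_\psi ,
$$
which implies the first bound.

For the second, take $\delta>0$ and use
$$
|f(p)|F_p\le\delta\tau_pF_p+(|f(p)|-\delta\tau_p)_+ .
$$
The last term vanishes unless $\tau_p\le C\|f\|_*^2/\delta^2$. So only a bounded number of the shells $j\le\tau_p<j+1$, $j=1,2,\dots$, contribute. By volume comparison, the contribution of one shell, divided by $M$, is at most $C\int(|f|-\delta j)_+d\sigma+o(1)$, with $C$ independent of $j$. Summing over $j$,
$$
\|{:}e_kf(p){:}\|_K\le C\langle k\rangle^3\delta+C\|f\|_\sigma^2/\delta+o(1).
$$
Now optimize $\delta$. Uniformity on compact sets follows from the first bound. ∎

The next estimate allows us to sum over all momentum transfers without losing a factor of the volume.

**Lemma 2.3.** *Let $\chi=1(|p|\le20)$, and let $X,Y$ be one-particle operators of norm at most one, independent of $q$. If $b_q=X\chi e_qYP^\perp$, or if $b_q=PXe_q\chi YP$, then*
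$$
\sum_{q\in\Lambda^*}\|{:}b_q{:}\psi\|^2\le CN\langle\mathcal N\rangle_\psi .
$$

*Proof.* We suppress a finite sum over spin. In the first case,
$$
{:}b_q{:}\psi=\int_\Lambda e^{iq\cdot x}\,c^*(X\chi\delta_x)\,c(P^\perp Y^*\delta_x)\psi\,dx .
$$
The creation operator has squared norm at most $\|\chi\delta_x\|^2\le Ch^{-d}$. By Plancherel's theorem, the sum is bounded by
$$
CL^dh^{-d}\langle d\Gamma(P^\perp Y^*YP^\perp)\rangle_\psi\le CN\langle\mathcal N\rangle_\psi .
$$
In the second case, ${:}b_q{:}=-\int e^{iq\cdot x}c(PY^*\chi\delta_x)c^*(PX\delta_x)\,dx$. We bound the annihilation operator in norm and use
$$
\int\|c^*(PX\delta_x)\psi\|^2dx={\rm Tr}\,PXX^*P(1-\gamma)\le\langle\mathcal N\rangle_\psi .\qquad∎
$$

## 3. Deformations of the Fermi sea: the two-body interaction

Let $F=-F$ be a finite subset of $\Gamma$. For $k\in F$, let $\varphi_k$ be a smooth complex function supported in $|p|\le3$, and put $\varphi_k=0$ for other $k$. Define
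$$
\Phi=\sum_ke_k\varphi_k(p),\qquad g=e^\Phi,\qquad G=g^{\otimes N},\qquad j_k=\int k\cdot v\,\varphi_k(v)\,d\sigma . \tag{3.1}
$$
For small $h$ we have $\Phi=\chi_0\Phi\chi_0$, where $\chi_0=1(|p|\le4)$. In particular, $G^{\pm1}$ preserve the Sobolev spaces $H^{\pm1}$.

Constants may now depend on $F$ and on finitely many derivatives of the $\varphi_k$. All estimates are uniform when these derivatives stay bounded. We use the identity
$$
[e_kf(p),e_lf'(p)]=e_{k+l}\big(f(p+hl)f'(p)-f(p)f'(p+hk)\big). \tag{3.2}
$$
It shows that each commutator of smooth symbols gains a factor $h$. Together with (2.2), it gives
$$
M^{-1}{\rm Tr}\,P[e_kf(p),e_{-k}f'(p)]=-\int k\cdot v\,ff'\,d\sigma+O(h). \tag{3.3}
$$

**Proposition 3.1.** *Up to an error which is $o(1)$ in $\|\cdot\|_K$,*
$$
GVG^{-1}=V-\sum_k\hat w(k)j_k\rho_k+\frac M2\sum_k\hat w(k)j_kj_{-k}. \tag{3.4}
$$

*Proof.* For $q\ne0$ put
$$
b_q=ge_qg^{-1}-e_q,\qquad y_q=2e_q+b_q,\qquad m_q={\rm Tr}\,Pb_q .
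$$
By (3.2) and Taylor's formula,
$$
\|b_q\|\le C\theta_q,\qquad \|b_q-[\Phi,e_q]\|\le Ch^2|q|\langle q\rangle . \tag{3.5}
$$
Since $\hat w$ is even,
$$
GVG^{-1}-V=\frac1{2M}\sum_q\hat w(q)\sum_{i\ne j}(y_{-q})_i(b_q)_j . \tag{3.6}
$$
The sum is a limit of symmetric truncations. These converge as forms on $H^1$, because the pair potential is bounded if $\kappa=0$ and square integrable if $d\le3$.

*Step 1: a splitting of $b_q$.* Call $q$ *low* if $h|q|\le8$, and *high* otherwise. For high $q$ we have $\chi_0e_q\chi_0=0$. Hence $b_q=b_q^-+b_q^+$, with
$$
\begin{array}{lll}
b_q^-=b_qP^\perp+Pb_qP,\quad & b_q^+=P^\perp b_qP\quad&(q\text{ low}),\\[2pt]
b_q^-=(g-1)e_q, & b_q^+=e_q(g^{-1}-1)\quad&(q\text{ high}).
\end{array}
$$
In both cases ${\rm Tr}\,Pb_q^+=0$ and $\|b_q^+\|_{HS}^2\le CN\theta_q^2$. We claim that
$$
\sum_{q\ne0}\theta_q^{-2}\Big(\|{:}b_q^-{:}\psi\|^2+\|({:}b_q^+{:})^*\psi\|^2\Big)\le CN\langle K\rangle_\psi . \tag{3.7}
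$$

For high $q$, $b_q^-=(g-1)\chi e_qP^\perp$, and $(b_q^+)^*$ has the same form with $-q$. So Lemma 2.3 applies directly. For low $q$, write $\varphi_k(p)=\int\check\varphi_k(y)e^{iy\cdot p}dy$. Then
$$
b_q=\int_0^1ds\sum_k\int dy\ \check\varphi_k(y)\,(e^{ihq\cdot y}-1)\ \big(e^{s\Phi}e_k\big)\,\chi e_q\chi\,\big(e^{iy\cdot p}e^{-s\Phi}\big).
$$
The cutoffs may be inserted because $\varphi_k(p+hq)-\varphi_k(p)$ is supported in $|p|\le11$. The two outer operators are bounded and independent of $q$, and $|e^{ihq\cdot y}-1|\le2\theta_q\langle y\rangle$. Lemma 2.3 and Minkowski's inequality therefore apply to $b_qP^\perp$, to $Pb_qP$ and to $(b_q^+)^*=Pb_q^*P^\perp$. This proves (3.7).

For any $b$ one has $\|d\Gamma(b)\psi\|^2\le\|d\Gamma(b)^*\psi\|^2+\|b\|_{HS}^2$. Apply this to $b_q^+$, and use (3.7), (2.3) and Lemma 2.1. The result is
$$
\sum_{q\neq 0}\hat w_1(q)\Big(\|{:}y_q{:}\psi\|^2+\|({:}y_q{:})^*\psi\|^2\Big)\le CM\langle K\rangle_\psi . \tag{3.8}
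$$
For the adjoint we used that $y_q^*$ is the operator $y_{-q}$ belonging to $-\Phi^*$, whose symbols obey the same bounds.

*Step 2: reordering.* The sum $\sum_{i\ne j}X_iY_j=d\Gamma(X)d\Gamma(Y)-d\Gamma(XY)$ is symmetric in $X$ and $Y$. We may therefore place $b_q^-$ on the right and $b_q^+$ on the left:
$$
\begin{aligned}
\sum_{i\ne j}(y_{-q})_i(b_q)_j={}&\big({:}y_{-q}{:}\ {:}b_q^-{:}+{:}b_q^+{:}\ {:}y_{-q}{:}\big)-d\Gamma(z_q)\\
&+\big(m_q\,{:}y_{-q}{:}+m_{-q}\,{:}b_q{:}+m_qm_{-q}\big),
\end{aligned} \tag{3.9}
$$
where $z_q=y_{-q}b_q^-+b_q^+y_{-q}$.

Apply the Schwarz inequality to the first bracket, using $\hat w\theta_q\le Ch\hat w_1^{1/2}$, (3.7) and (3.8). Its contribution to the expectation of (3.6) is at most
$$
CM^{-1}h\,(M\langle K\rangle_\psi)^{1/2}(N\langle K\rangle_\psi)^{1/2}\le Ch^{1/2}\langle K\rangle_\psi .
$$

*Step 3: the exchange terms $z_q$.* For high $q$, the relation $\chi_0e_{\pm q}\chi_0=0$ gives
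$$
z_q=e_{-q}(g-g^{-1})e_q-e_q(g-g^{-1})e_{-q}.
$$
This is odd in $q$, so the high momenta cancel exactly. What remains is $Z=\sum_{\rm low}\hat w(q)z_q$.

By (2.3), $\sum_{\rm low}\hat w(q)|q|\le CM$. Thus $\|Z\|\le ChM$, and Lemma 2.2(a) gives $M^{-1}\|{:}Z{:}\|_K\le Ch^{1/2}$.

To estimate ${\rm Tr}\,PZ$, let $P_g=g^{-1}Pg$. For low $q$,
$$
t_q:=\tfrac12{\rm Tr}\,P(z_q+z_{-q})={\rm Tr}\,P_ge_{-q}P_ge_q-{\rm Tr}\,Pe_{-q}Pe_q .
$$
By (2.1) we have $\|[P,\Phi]\|_1\le CM$. Therefore
$$
P_g-P=\int_0^1e^{-s\Phi}[P,\Phi]e^{s\Phi}ds \tag{3.10}
$$
has trace norm at most $CM$, and $|t_q|\le CM$.

We also need a bound which is small for small $q$. The part of $t_q$ linear in $\Phi$ is
$$
{\rm Tr}\,[P,\Phi]\,(e_{-q}Pe_q+e_qPe_{-q}).
$$
It vanishes, since in the plane-wave basis the second factor is diagonal and the first has zero diagonal. By (3.5), it follows that $|t_q|\le CMh|q|\langle q\rangle$.

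The two bounds together give $|t_q|\le CMh^{1/2}|q|$. Hence $M^{-1}|{\rm Tr}\,PZ|\le Ch^{1/2}M$, which is negligible.

*Step 4: the direct terms.* The last bracket of (3.9) contributes
$$
\sum_q\hat w(q)\frac{m_{-q}}M\big(\rho_q+{:}b_q{:}\big)+\frac M2\sum_q\hat w(q)\frac{m_q}M\frac{m_{-q}}M . \tag{3.11}
$$
By periodicity, $m_q=0$ unless $q\in\Gamma$. For fixed $q\in\Gamma$, (3.3) and (3.5) give $m_{-q}/M\to-j_q$.

To control the sum, write $m_q={\rm Tr}\,(P_g-P)e_q$. Multiplying by a component of $q$ amounts to commuting $P_g-P$ with a component of $i\nabla$. This derivation annihilates $P$ and multiplies each $\varphi_k$ by a component of $-k$. So (3.10) and the Leibniz rule give $|m_q|\le C_nM|q|^{-n}$ for every $n$.

By Lemma 2.2, $\|\rho_q\|_K\le C\langle q\rangle^3$ and $\|{:}b_q{:}\|_K\le Ch^{1/2}|q|$. Dominated convergence in (3.11) now yields (3.4). ∎

## 4. Bosonization

We first specify the meaning of (1.3). For fixed $h$ and $L$, the forms $H_A(t)$ are bounded on $H^1$. Their real parts are coercive after adding a constant, uniformly in $t$. By Lions' theorem [14], the Cauchy problem $\dot\psi+H_A\psi=f$, with $f\in L^2(H^{-1})$ and initial value in $L^2$, has a unique solution in $L^2(H^1)\cap H^1(H^{-1})$. For vectors in this space, $\frac d{dt}\|\psi\|^2=2\,{\rm Re}\langle\psi,\dot\psi\rangle$. The solution operator for $zA$ is the inverse of a polynomial family of isomorphisms, so $\Xi(zA)$ is entire.

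**Proposition 4.1.** *For admissible $A$, uniformly in $|z|\le6$,*
$$
M^{-1}\log|\Xi(zA)|\le-{\rm Re}\,\big(z^2S^\star(A)\big)+o(1).
$$

*Proof. Step 1: the uniform modes.* The mode $\hat A_0(t,0)$ drops out of both (1.3) and (1.4), so we set it to zero.

Let $\alpha=\int\hat{\mathbf A}(t,0)dt$. Replace $\mathbf A$ by $\mathbf A-\alpha\beta(t)$, where $\beta$ is smooth, has integral one, and is supported at times later than $A$. Since $\Psi_0$ is an eigenvector of the total momentum, this multiplies $\Xi(zA)$ exactly by
$$
\exp\Big(-\tfrac12z^2hN\,\alpha\cdot\alpha\int\beta^2dt\Big).
$$
It adds $\frac12\rho\,\alpha\cdot\alpha\int\beta^2dt$ to $S^\star$. By (2.1), we may thus assume $\alpha=0$. Then $\int l_A\,dt=0$, and $l_A$ can be omitted.

*Step 2: the transformed generator.* Let the $\varphi_k$ in (3.1) depend on $t$. We take them continuous, piecewise $C^1$ and compactly supported in $t$, with values in the smooth functions of $p$. If $\dot\psi=-(H_A-E)\psi$, then $\xi=G\psi$ solves
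$$
\dot\xi=-(\tilde H-E)\xi,\qquad \tilde H=GH_AG^{-1}-\dot GG^{-1}.
$$
Since $G=1$ for large $|t|$, the amplitude $\Xi$ is unchanged. Put
$$
a_k(t,p)=-i\hat A_0(t,k)-p\cdot\hat{\mathbf A}(t,k),\qquad r_k=a_k-\dot\varphi_k-k\cdot p\,\varphi_k-\hat w(k)j_k . \tag{4.1}
$$
We always choose $\varphi_0=\int_{-\infty}^ta_0(s,p)\,ds$ for $|p|\le2$, cut off smoothly in $p$. This has compact support in $t$ by Step 1, and $r_0=0$ for $|p|\le 2$.

We claim that, uniformly in $t$ and up to $o(1)$ in $\|\cdot\|_K$,
$$
\tilde H(t)=H+M\mathcal E(t)+\sum_{k\in\Gamma}{:}e_kr_k(t,p){:}\,, \tag{4.2}
$$
where
$$
\mathcal E(t)=\frac\rho2\sum_k\hat{\mathbf A}(t,k)\cdot\hat{\mathbf A}(t,-k)-\frac12\sum_k\int k\cdot v\ \varphi_k\,(a_{-k}+r_{-k})\,d\sigma . \tag{4.3}
$$

The one-particle part of $H_A$ is $p^2/2h+a+\frac h2\mathbf A^2$, where $a=\sum_ke_ka_k(t,p+hk/2)$. Set
$$
D=\dot\Phi-[\Phi,p^2/2h]=\sum_ke_k\big(\dot\varphi_k+k\cdot(p+hk/2)\varphi_k\big).
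$$
We have $\dot gg^{-1}=\int_0^1e^{s\Phi}\dot\Phi e^{-s\Phi}ds$. Taylor's formula and (3.2) therefore show that the one-particle part of $\tilde H$ is
$$
\frac{p^2}{2h}+(a-D)+\Big[\Phi,\,a-\frac12D\Big]+\frac h2\mathbf A^2+O(h^2),
$$
with the remainder bounded in operator norm. The sums over the modes of $A$ converge because $\hat A$ decays rapidly, while the bounds from (3.2) grow polynomially.

The remainder contributes at most $Ch^2N\le ChM$ to $\tilde H$. The two terms before it have norm $O(h)$. By Lemma 2.2(a), they may be replaced by their traces against $P$. The same lemma allows us to drop the shifts $hk/2$ in $a-D$, which have zero trace against $P$.

Adding (3.4), we obtain the operator terms of (4.2). By (3.3), the scalar terms, divided by $M$, tend to
$$
\frac\rho2\sum_k\hat{\mathbf A}(t,k)\cdot\hat{\mathbf A}(t,-k)-\sum_k\int k\cdot v\,\varphi_k\Big(a_{-k}-\frac12D_{-k}\Big)d\sigma+\frac12\sum_k\hat w(k)j_kj_{-k},
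$$
where $D_k=a_k-r_k-\hat w(k)j_k$. The terms containing $\hat w$ cancel, leaving (4.3).

*Step 3: removing the source.* Let $k\ne0$. On the Fermi surface, $r_k=0$ is the linear equation
$$
\dot\varphi_k+\mathcal L_k\varphi_k=a_k,\qquad \mathcal L_k=B_k\,(k\cdot v),\qquad B_k=1+\hat w(k)|1\rangle\langle1| , \tag{4.4}
$$
in $L^2(d\sigma)$. We have $1\le B_k\le C$ on $\Gamma\setminus\{0\}$. The bounded operator $\mathcal L_k$ is self-adjoint for the scalar product $(f,B_k^{-1}f')$. It is injective, since $k\cdot v\neq0$ almost everywhere. Consequently
$$
\varphi_k^\star(t)=\int_{-\infty}^te^{-(t-s)\mathcal L_k}1(\mathcal L_k>0)\,a_k(s)\,ds-\int_t^\infty e^{-(t-s)\mathcal L_k}1(\mathcal L_k<0)\,a_k(s)\,ds
$$
solves (4.4). Its norm is bounded by $C\int\|a_k\|_\sigma ds$, and it tends to zero as $t\to\pm\infty$ by dominated convergence.

By the spectral theorem, $k\cdot v\,\varphi_k^\star=B_k^{-1}\mathcal L_k\varphi_k^\star$ is square integrable in $t$. Its Fourier transform is
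$$
k\cdot v\,(i\omega+\mathcal L_k)^{-1}a^+=\frac{k\cdot v}{i\omega+k\cdot v}\Big(a^+-\frac{\hat w(k)\langle a^+\rangle}{1+\hat w(k)\langle1\rangle}\Big).
$$
Hence, if we insert $\varphi=\varphi^\star$ and $r=0$ in (4.3), Plancherel's theorem gives $\int\mathcal E\,dt=S^\star(A)$.

The function $\varphi^\star$ need not be smooth in $v$ or compactly supported in $t$, so we approximate it. Put
$$
\eta(t)=C_0\sum_k\langle k\rangle^3\|r_k(t)\|_\sigma .
$$
Given $\varepsilon>0$, we can choose $\varphi$ as in Step 2, independent of $h$ and $L$, such that
$$
\sup_t\eta(t)+\int\eta\,dt+\Big|\int\mathcal E\,dt-S^\star(A)\Big|\le\varepsilon . \tag{4.5}
$$
This takes three successive approximations.

1. Keep only the modes in a large finite set $F$. The others have $r_k=a_k$, and their contribution to (4.5) is small because $\hat A$ decays rapidly.

2. For $k\in F\setminus\{0\}$, multiply $\varphi_k^\star$ by $\zeta(t/T)$, where $\zeta\in C_c^\infty$ equals one near the origin. For large $T$ the remainder is $r_k=-T^{-1}\zeta'(t/T)\varphi_k^\star$. It tends to zero in $L^1\cap L^\infty(dt)$, because $\varphi_k^\star$ vanishes at infinity. Since $\varphi_k$ stays bounded, the change in $\int\mathcal E\,dt$ also tends to zero.

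3. With $T$ fixed, project onto spherical harmonics of large bounded degree. The functions $\varphi_k$ and $\dot\varphi_k$ have precompact ranges in $L^2(d\sigma)$, so they are approximated uniformly in $t$. Extend the result off the sphere with a smooth radial cutoff.

*Step 4: the norm estimate.* For the potential $zA$ use the symbols $z\varphi_k$. Then $r_k$ becomes $zr_k$, and $\mathcal E$ becomes $z^2\mathcal E$.

By Lemma 2.2(b), the last term of (4.2) has $\|\cdot\|_K$-norm at most $6\eta(t)+o(1)$, uniformly in $t$ and $|z|\le6$. Here the first bound of that lemma controls the tail of the sum over $k$.

Take $\varepsilon<1/12$. Since $K=H-E+M$ and $H-E\ge0$, we obtain, for small $h$,
$$
{\rm Re}\,\langle\xi,(\tilde H(t)-E)\xi\rangle\ \ge\ M\big({\rm Re}\,z^2\mathcal E(t)-6\eta(t)-o(1)\big)\|\xi\|^2 .
$$
Integrate the resulting inequality for $\frac d{dt}\|\xi\|^2$ over a fixed time interval containing the supports of $A$ and $\varphi$. By (4.5),
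$$
M^{-1}\log|\Xi(zA)|\le-{\rm Re}\,\big(z^2S^\star(A)\big)+42\,\varepsilon+o(1).
$$
Since $\varepsilon$ is arbitrary, the proposition follows. ∎

Setting $z=1$ proves (1.6).

## 5. From the upper bound to the scaling limit

**Lemma 5.1.** *Let $f$ be entire, with $f(0)=1$ and $|f(z)|\le e^\delta$ for $|z|\le6$. Continue $\log f$ from $\log f(0)=0$ along $[0,1]$, passing above the zeros. Then*
$$
\int_0^1|\log f(s)|\,ds\le C\delta ,
$$
*with a universal constant $C$.*

*Proof.* Let $z_j$ be the zeros in $|z|<3$. Jensen's formula gives $\sum_j\log(6/|z_j|)\le\delta$. Write
$$
f(z)=f_0(z)\prod_j\frac{1-z/z_j}{1-\bar z_jz/9}.
$$
On $|z|=3$, each factor of the product has modulus $3/|z_j|>1$. Thus $|f_0|\le e^\delta$ in that disc. Moreover $f_0$ has no zeros in its interior, and $f_0(0)=1$. The Borel–Carathéodory inequality gives $|\log f_0|\le\delta$ for $|z|\le1$.

Along $[0,1]$, the argument of the $j$-th factor is bounded by $2\pi$. The logarithm of its modulus has $L^1$-norm at most $C+|\log|z_j||$. Both are bounded by $C\log(6/|z_j|)$, and we sum over $j$. ∎

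*Proof of the Theorem.* Apply Lemma 5.1 to
$$
f(z)=\Xi(zA)\,e^{Mz^2S^\star(A)} .
$$
By Proposition 4.1 we may take $\delta=o(M)$, uniformly in $L$ and $\Psi_0$. Dividing by $M$ gives (1.7). ∎

**Remark 5.1.** If $d=1$ and $L$ is fixed, then $M$ is constant and $\delta\to0$. There are then no zeros $z_j$ for large $\lambda$, and $S(A)\to L\,S^\star(A)$ without any average.

## 6. Some applications

**Charge fluctuations and the plasmon gap.** The exponential of a smeared charge is a smooth version of the Wilson operator of the field $b$ in [1]. For $k\ne0$ let
$$
\Sigma(k)=\int\frac{d\omega}{2\pi}\,\Pi(\omega,k).
$$

**Corollary 6.1.** *Let $f$ be real, smooth and $\ell$-periodic, with mean zero. Then, uniformly in $L$,*
$$
\frac1M\log\Big\langle\Psi_0,\,e^{\sum_jf(x_j)}\Psi_0\Big\rangle\longrightarrow\frac12\sum_{k\ne0}\Sigma(k)|\hat f(k)|^2 . \tag{6.1}
$$
*Suppose also that $M\to\infty$, which is automatic for $d\geq2$. Let $F\subset\Gamma\setminus\{0\}$ be finite and symmetric. Under $|\Psi_0|^2$, the modes $\mu_k=M^{-1}\sum_je^{-ik\cdot x_j}$, $k\in F$, satisfy a large deviation principle with speed $M$ and rate function*
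$$
\frac12\sum_{k\in F}\frac{|\mu_k|^2}{\Sigma(k)} .
$$

*Proof.* Let $\vartheta=-i(1+t)f$. Take $A=d\vartheta$ for $-1<t<0$, and $A=0$ at other times. By gauge covariance, the evolution in the potential $sA$ carries $\Psi_0$ to $e^{s\sum f(x_j)}\Psi_0$ at time zero. So $\Xi(sA)$ is the moment generating function of $\sum_j f(x_j)$.

As a distribution, $A$ differs by a gradient from $(-i\delta(t)f,\mathbf 0)$. By gauge invariance of (1.4),
$$
S^\star(A)=-\frac12\sum_{k\neq0}\Sigma(k)|\hat f(k)|^2 .
$$
The functions $s\mapsto M^{-1}\log\Xi(sA)$ are convex. They converge in $L^1(0,2)$, by the Theorem applied to $2A$. Hence they converge at $s=1$, which is (6.1).

The last assertion follows from the Gärtner–Ellis theorem [15]: if the scaled logarithmic moment generating function has a finite, differentiable limit everywhere, then the large deviation principle holds, with its Legendre transform as rate function. ∎

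Thus the Gaussian theory of the field $b$ gives the correct exponential rate for events of probability $e^{-cM}$.

In the Coulomb case, as $k\to0$,
$$
\frac{\Pi(\omega,k)}{|k|^2}\longrightarrow\frac{\rho}{\omega^2+\omega_p^2},\qquad \omega_p^2=\kappa^2\rho .
$$
The poles display the plasmon gap. The left side is bounded by $\min(\kappa^{-2},\rho\,\omega^{-2})$, so $\Sigma(k)\sim\rho|k|^2/2\omega_p$.

**The orthogonality catastrophe.** In [1] this effect is derived under Assumption P. We can now prove it for smooth sources in the model (1.1).

**Corollary 6.2.** *Let $d\ge2$, and let $U\neq0$ be real, smooth and $\ell$-periodic, with mean zero. Let $Q_U$ project onto the ground states of $H+\sum_jU(x_j)$. Then*
$$
M^{-1}\log\|Q_U\Psi_0\|\to-\infty .
$$
*In particular, for $L=\ell$ the overlap decays faster than $e^{-c\lambda^{d-1}}$, for every $c$.*

*Proof.* Take $\mathbf A=0$ and $A_0=iU$ during a time interval of length $t$. Let $\Pi(0,k)=d\rho/(1+d\rho\,\hat w(k))$ be the static limit of (1.5). By (1.4), $S^\star(A)=-t\,I+\Delta(t)$, where
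$$
I=\frac12\sum_{k\ne0}\Pi(0,k)|\hat U(k)|^2,
$$
$$
\Delta(t)=\frac12\sum_{k\neq0}|\hat U(k)|^2\int\frac{d\omega}{2\pi}\big(\Pi(0,k)-\Pi(\omega,k)\big)\frac{4\sin^2(\omega t/2)}{\omega^2}.
$$
The difference
$$
\Pi_0(0,k)-\Pi_0(\omega,k)=\int\frac{\omega^2}{\omega^2+(k\cdot v)^2}\,d\sigma
$$
is at most $C\min(1,|\omega|)$ on $\Gamma\setminus\{0\}$. As $\omega\to0$ it is asymptotic to $\pi\sigma_0|\omega|/|k|$, where $\sigma_0=\nu(2\pi)^{-d}|S^{d-2}|$. Therefore
$$
\lim_{t\to\infty}\frac{\Delta(t)}{\log t}=\sigma_0\sum_{k\ne0}\frac{|\hat U(k)|^2}{|k|\,(1+d\rho\,\hat w(k))^2}>0 . \tag{6.2}
$$

Let $E+M\epsilon(s)$ be the ground state energy of $H+s\sum_jU(x_j)$. The function $\epsilon$ is concave, vanishes at zero, and is nonpositive, since $\Psi_0$ is a trial state. Hence it is nonincreasing for $s\geq 0$.

The spectral theorem gives $t\,\epsilon(s)\le M^{-1}S(sA)$. Average this over $1-\delta\le s\le1$ and use (1.7). Letting $\delta\to0$ and then $t\to\infty$, we find $\limsup_{\lambda\to\infty}\epsilon(1)\le-I$.

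The spectral theorem also gives $\|Q_U\Psi_0\|^2\le e^{tM\epsilon(1)}\,\Xi(A)$. By (1.6),
$$
\limsup_{\lambda\to\infty}M^{-1}\log\|Q_U\Psi_0\|^2\le-\Delta(t)
$$
for every $t$. The claim follows from (6.2). ∎

The coefficient in (6.2) has the screened form found in eq. (7.22) of [1].
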